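\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Compl}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\bf 1}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fG}{{\mathfrak G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Dispersive bounds for atoms and molecules\\ below the three-cluster threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the sharp dispersive estimate
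$\|e^{-itH}f(H)P_c\|_{1\to\infty}\les\la t\ra^{-3/2}$ for the Hamiltonian of an
arbitrary atom, ion or molecule, with any number of particles, exact Coulomb
interactions and any statistics. The smooth cutoff $f$ is supported below the
three-cluster threshold, which for an atom is the threshold of double ionization,
and vanishes near the two-cluster thresholds. For the part of the propagator that
connects two-cluster channels, the same bound holds at every non-threshold energy.
There is no smallness or genericity assumption, and embedded eigenvalues are allowed.
\end{abstract}

\section{Introduction}

A free particle in $\R^3$ spreads at a definite rate:
$\|e^{it\Delta}\|_{1\to\infty}\les|t|^{-3/2}$. A large literature extends this
inequality to a single particle in a potential that decays faster than $|x|^{-2}$.
The Hamiltonians of atomic physics meet neither restriction. After removal of the
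center of mass, $N\ge3$ particles in $\R^3$ with charges $Z_j\in\R$ are governed by
\begin{equation}\label{eq:H}
H=-\Delta+\sum_{i<j}\frac{Z_iZ_j}{|x_i-x_j|}.
\end{equation}
This potential is of long range in most directions of the configuration space,
and in the others it does not decay at all. We prove a dispersive estimate for
\eqref{eq:H} with no restriction on $N$, the masses or the charges.

Let $P_c$ project onto the continuous spectral subspace of $H$ among the wave
functions with prescribed statistics. Let $\Sigma$ be the lowest energy at which the
system can break up into three clusters. Below $\Sigma$ it can only break up into two
bound clusters. The energies at which a new pair of bound clusters becomes available
are the \emph{two-cluster thresholds}, and they are locally finite in
$(-\infty,\Sigma)$. Precise definitions are given in Section~\ref{sec:clusters}.

\begin{theorem}\label{thm:main}
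Let $f\in C_c^\infty((-\infty,\Sigma))$ and suppose that $\supp f$ contains no
two-cluster threshold. Then
\begin{equation}\label{eq:main}
\big\|e^{-itH}f(H)P_c\big\|_{1\to\infty}\les\la t\ra^{-\frac32}.
\end{equation}
The reverse inequality also holds, unless $f(H)P_c=0$.
\end{theorem}

For example, if
$H=-\Delta_1-\Delta_2-Z|x_1|^{-1}-Z|x_2|^{-1}+|x_1-x_2|^{-1}$ is a helium-like atom,
the theorem covers all negative energies except $-Z^2/4n^2$, $n\ge1$. For a general
atom it covers the range between single and double ionization, except for the levels
of the singly ionized atom. Interpolation with the $L^2$ bound gives decay at the
rate $\la t\ra^{-3(1/2-1/p)}$ from $L^{p'}$ to $L^p$, $2\le p\le\infty$.

The first $L^1\to L^\infty$ estimates for $-\Delta+V$ with large $V$ are due to
Journ\'e, Soffer and Sogge~\cite{JSS}. After work of Yajima~\cite{Yaj}, Rodnianski
and Schlag~\cite{RS}, and Goldberg and Schlag~\cite{GS}, the decay required in $\R^3$
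was lowered to $\la x\ra^{-2-\eps}$ by Goldberg~\cite{Gol}, whose paper is our
starting point. Beceanu and Goldberg~\cite{BG} reached the scaling-critical Kato
class. Results for Coulomb decay are recent and concern one particle. Black, Toprak,
Vergara and Zou~\cite{BTVZ} treat radial data in the repulsive case, Hoshiya and
Taira~\cite{HT} work on the line, and Gao, Jia and Zhang~\cite{GJZ} treat hydrogen by
means of its explicit Green's function. For many-body systems one has asymptotic
completeness \cite{Der,SS}, decay and propagation estimates in weighted $L^2$ spaces
\cite{JMP,Sk1,HSS,Ash}, detailed information on two-cluster scattering
\cite{Sk2,Bom,SW}, and Strichartz estimates when the interactions are small and of
short range~\cite{Hong}. We know of no published $L^1\to L^\infty$ decay estimate for
a Coulomb system of more than two particles.

Some restriction at thresholds is to be expected, since for hydrogen the threshold
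slows the decay to $|t|^{-1}$~\cite{GJZ}. The restriction to energies below $\Sigma$
may be a limitation of the method. We remove it for initial and final states that
consist of two bound clusters (Theorem~\ref{thm:channel}). We do not prove
\eqref{eq:main} for general data above $\Sigma$.

The proof uses neither a Born series nor an explicit Green's function. We follow the
initial state forward in time, and the final state backward, only until each has passed
its closest approach to the origin. Up to that moment a four-term WKB expansion is
accurate enough, and the forward singularity of Coulomb scattering is never met. The
errors made by stopping there are outgoing, and Mourre theory shows that their
interaction decays integrably in time. What remains is an overlap of two Gaussian waves,
which can be summed over all distances from the origin without a logarithmic loss.
The two-sided use of Duhamel's formula and of Fourier $L^1$ norms is in the spirit
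of~\cite{JSS}. The WKB construction is a two-cluster form of the parametrix of
Isozaki and Kitada~\cite{IK}; related constructions are used for scattering
amplitudes in \cite{Sk2,Bom}.

\subsection{Clusters and Channels}\label{sec:clusters}

The configuration space is $X=\{x\in\R^{3N}:\sum m_jx_j=0\}$ with the norm
$|x|^2=\sum2m_j|x_j|^2$, and $\Delta$ is its Laplacian. We allow $m_1=\infty$, in which
case the constraint is $x_1=0$ and the first term of the norm is omitted.
Let $\fG$ be a group of permutations of the particles which preserve masses and charges,
and let $D$ be a representation of $\fG$ by real orthogonal $d\times d$ matrices.
Then $\fG$ acts on $L^2(X;\Compl^d)$ by $(\pi\psi)(x)=D(\pi)\psi(\pi^{-1}x)$. The
physical space $\cH$ consists of the invariant functions, and the average over $\fG$ is
the orthogonal projection $P$ onto $\cH$. For electrons, $D(\pi)$ permutes the spins and
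multiplies by the sign of $\pi$. The trivial group is allowed. The projection $P_c\le P$
is onto the continuous subspace of $H|_{\cH}$.

Let $a$ be a partition of the particles into two clusters. There is an orthogonal
splitting $x=(y,z)$, where $y\in\R^3$ is a multiple of the vector between the two centers
of mass and $z=z_a$ collects the coordinates within the clusters. Accordingly
\[
H=H_a+I_a,\qquad H_a=-\Delta_y+h_a,
\]
where $h_a$ acts in $z$ and $I_a$ is the interaction between the clusters. The
permutations which preserve each cluster act in $z$ alone. Let $P_a$ be their average,
and let $\cK_a$ be the range of $P_a$ in $L^2_z$. Note that $PP_a=P$. We set
\[
\Sigma=\min_a\ \inf\sigma_{\rm ess}(h_a|_{\cK_a}).
\]
A \emph{channel} is a pair $\alpha=(a,\lambda_\alpha)$, where $\lambda_\alpha$ is a
discrete eigenvalue of $h_a|_{\cK_a}$. The numbers $\lambda_\alpha$ are the two-cluster
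thresholds. We write $\Pi_\alpha$ for the orthogonal projection onto the eigenspace,
acting in the $z$ variable. The eigenfunctions are bounded and rapidly decreasing, so
$\Pi_\alpha$ is bounded on $L^1(X)$.

Let $A=-\frac i2(x\cdot\nabla+\nabla\cdot x)$ be the generator of dilations. It commutes
with $P$, and it splits as $A=A_y+A_z$.

\begin{definition}
An energy $E$ is \emph{regular} if it is not a two-cluster threshold and
\begin{equation}\label{eq:Mourre}
g(H)\,i[H,A]\,g(H)\ge\theta g(H)^2+K\quad\text{on }\cH
\end{equation}
for some $\theta>0$, some compact $K$, and some real $g\in C_c^\infty(\R)$ equal to one
near $E$.
\end{definition}

By the theorem of Perry, Sigal and Simon~\cite{PSS} (see also \cite{FH1}), every energy
is regular except possibly zero and the eigenvalues of proper subsystems, taken without
statistics. These thresholds form a closed countable subset of $(-\infty,0]$. In
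particular all positive energies are regular. Theorem~\ref{thm:main} will be deduced
from the following result, in which the energy may lie above $\Sigma$.

\begin{theorem}\label{thm:channel}
Let $f\in C_c^\infty(\R)$ be supported in the set of regular energies. For any two
channels $\alpha$ and $\beta$,
\begin{equation}\label{eq:channel}
\big\|\Pi_\beta\,e^{-itH}f(H)P_c\,\Pi_\alpha\big\|_{1\to\infty}\les\la t\ra^{-\frac32}.
\end{equation}
The bound remains true if, on one or both sides, the channel projection is replaced by
$\la x\ra^{-2}$ and the corresponding space $L^1$ or $L^\infty$ by $L^2$.
\end{theorem}

We use three standard facts. First, commuting a weight through the resolvent gives
\begin{equation}\label{eq:local}
\big\|\la x-x_0\ra^{k}(H-\zeta)^{-1}\la x-x_0\ra^{-k}\big\|_{L^2\to H^2}
\les|\Im\zeta|^{-|k|-1},\qquad k\in\Z,
\end{equation}
uniformly in $x_0$ and in bounded $\zeta$. The same is true of the other Schr\"odinger
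operators that appear below. Second, for $g\in C_c^\infty(\R)$ with almost analytic
extension $\tilde g$, the Helffer--Sj\"ostrand formula transfers \eqref{eq:local} to
$g(H)$ and yields
\begin{equation}\label{eq:HS}
g(H)-g(H')=\frac1\pi\int_\Compl\bar\partial\tilde g(\zeta)\,
(H-\zeta)^{-1}(H'-H)(H'-\zeta)^{-1}\,d^2\zeta .
\end{equation}
Negative powers of $|\Im\zeta|$ are harmless in this integral. Third, the kernel of
$e^{-H}$ is bounded by a Gaussian, because the potential is in the Kato class
\cite[Sections B.6--B.7]{Sim}.

Throughout, $U(t)=e^{-itH}$, $\hat y=y/|y|$, and $(\psi,\psi')=\int\psi\cdot\psi'\,dx$ is
the \emph{bilinear} pairing. Since $H$ and $D$ are real, $P$ and all functions of $H$ are
symmetric with respect to this pairing. Sections~\ref{sec:out} and \ref{sec:in} treat
outgoing and incoming waves respectively, and Section~\ref{sec:proof} combines them.

\section{The Outgoing Case}\label{sec:out}

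We measure the extent to which $\psi\in L^2$ is outgoing by
\[
\|\psi\|_+=\sup_{\rho\ge1}\Big(\rho^{-\frac12}\|\one_{A\le\rho}\psi\|_2
+\rho^{2}\|\one_{A\le-\rho}\psi\|_2\Big).
\]
The growth $\rho^{1/2}$ is that of an outgoing wave with amplitude $|y|^{-1}$ in $\R^3$.
Localized functions also qualify, because
\begin{equation}\label{eq:locout}
\|\psi\|_+\les\|\psi\|_2+\|A^2\psi\|_2\les\|\la x\ra^2\psi\|_{H^2}.
\end{equation}

Let $f$ be as in Theorem~\ref{thm:channel}. Write $f(E)=\int\hat f(u)e^{iuE}du$ and
define a retarded version of $U(\tau)f(H)$ by
\[
T(\tau)=\int_0^\infty\hat f(\tau-\sigma)U(\sigma)\,d\sigma .
\]
Let $Q$ be the orthogonal projection onto the eigenfunctions of $H|_{\cH}$ with
eigenvalues in $\supp f$, so that $f(H)P_c=f(H)(P-Q)$.

\begin{theorem}\label{thm:out}
For all $\tau\in\R$ and $\psi,\psi'\in L^2$,
\[
\big|\big((P-Q)T(\tau)\psi,\psi'\big)\big|\les\la\tau\ra^{-\frac32}\|\psi\|_+\|\psi'\|_+ .
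\]
\end{theorem}

\subsection{The Mourre Estimate and Its Consequences}

We first check that the energies in Theorem~\ref{thm:main} are regular. This is the
usual argument, included in order to keep track of the statistics.

\begin{proposition}\label{prop:Mourre}
Every $E<\Sigma$ which is not a two-cluster threshold is regular.
\end{proposition}
\begin{proof}
There is a constant $c>0$ such that every $x\in X$ admits a partition $a$ with
\begin{equation}\label{eq:sep}
|x_i-x_j|\ge c|x|\quad\text{whenever $i$ and $j$ lie in different clusters.}
\end{equation}
Hence there are smooth functions $j_a$, homogeneous of degree zero for large $x$, such that
$\sum j_a^2=1$, $j_a$ commutes with $P_a$, and $j_aI_a=O(|x|^{-1})$ at infinity.
By the resolvent identity $j_ag(H)-g(H_a)j_a$ is compact for $g\in C_c^\infty(\R)$.
If $\supp g\subset(-\infty,\Sigma)$, then
\begin{equation}\label{eq:finite}
g(H_a)P_a=\sum_\alpha g(-\Delta_y+\lambda_\alpha)\Pi_\alpha ,
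\end{equation}
a finite sum over channels belonging to $a$. Modulo compact operators, the left side of
\eqref{eq:Mourre} is
\[
\sum_aPj_a\,g(H_a)P_a\big(-2\Delta_y+i[h_a,A_z]\big)g(H_a)P_a\,j_aP .
\]
Suppose $g$ is supported close to $E$. The terms containing
$\Pi_\alpha i[h_a,A_z]\Pi_\beta$ vanish. For $\alpha=\beta$ this is the virial theorem, and
for $\alpha\ne\beta$ the two Fourier multipliers have disjoint supports. On the support of
each multiplier $-2\Delta_y\ge\theta>0$. This proves \eqref{eq:Mourre}.
\end{proof}

Since \eqref{eq:Mourre} holds on $\supp f$, the projection $Q$ has finite rank~\cite{Mou}.
All iterated commutators ${\rm ad}_A^kH$ are $H$-bounded. Under these two conditions the
functions in $\Ran Q$ belong to the domain of every power of $A$~\cite{MW}. They also decay
exponentially~\cite{FH2}. (The proof of that fact uses only \eqref{eq:Mourre} at the
eigenvalue and radial weights, so it applies in $\cH$.) Therefore
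\begin{equation}\label{eq:Q}
\la x\ra^2Q\la x\ra^2\quad\text{and all }{\rm ad}_A^kQ\text{ are bounded.}
\end{equation}

We use the minimal velocity bound of Hunziker, Sigal and Soffer
\cite[Theorem~1.1]{HSS}. It concerns self-adjoint operators $\tilde H$ and $A$ such that
${\rm ad}_A^kg(\tilde H)$ is bounded for all $k$ and all $g\in C_c^\infty(\R)$, and such that
$i[\tilde H,A]\ge\theta$ on the spectral subspace of an open interval $J$. It states that for
$g\in C_c^\infty(J)$, $0<\vartheta<\theta$, and every $n$,
\begin{equation}\label{eq:HSS}
\sup_{\nu\in\R}\big\|\one_{A\le\nu+\vartheta\tau}\,e^{-i\tau\tilde H}g(\tilde H)\,
\one_{A\ge\nu}\big\|\les\tau^{-n},\qquad\tau>0 .
\end{equation}
We also use the elementary bound (compare \cite[(3.8)]{HSS})
\begin{equation}\label{eq:offdiag}
\|\one_{A\le\nu'}B\one_{A\ge\nu}\|\les(\nu-\nu')^{-n}\|{\rm ad}_A^nB\|,\qquad\nu>\nu' .
\end{equation}

\begin{lemma}\label{lem:prop}
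There exists $\vartheta>0$ such that for all $\tau\ge0$, $\nu,\nu'\in\R$ and $n$,
\begin{equation}\label{eq:prop}
\big\|\one_{A\le\nu'}U(\tau)f(H)(P-Q)\one_{A\ge\nu}\big\|
\les\big\la(\nu-\nu'+\vartheta\tau)_+\big\ra^{-n}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde H=H+MQ$ on $\cH$, with $M$ so large that $\tilde H$ has no eigenvalue in
$\supp f$. Then $U(\tau)f(H)(P-Q)=e^{-i\tau\tilde H}f(\tilde H)P$. By \eqref{eq:Q}, the
estimate \eqref{eq:Mourre} and the commutator bounds persist for $\tilde H$. In the absence
of eigenvalues the compact term can be dropped on small intervals. After a partition of
unity, \eqref{eq:HSS} therefore holds with $g=f$.

Put $L=\nu-\nu'+\vartheta\tau$. We may assume that $L$ is large. If $L\le C\la\tau\ra^2$, then
\eqref{eq:HSS} implies \eqref{eq:prop}. Otherwise $\nu-\nu'\ge L/2$. The
Helffer--Sj\"ostrand formula gives
$\|{\rm ad}_A^n(U(\tau)f(H))\|\les\la\tau\ra^{n+2}$, so \eqref{eq:offdiag} bounds the left side
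of \eqref{eq:prop} by a multiple of $L^{1-n/2}$. Since $n$ is arbitrary, this suffices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:out}}

Normalize $\|\psi\|_+=\|\psi'\|_+=1$ and put $\phi=\overline{\psi'}$. Complex conjugation
changes the sign of $A$, so $\|\one_{A\ge-\rho}\phi\|_2\le\rho^{1/2}$ and
$\|\one_{A\ge\rho}\phi\|_2\le\rho^{-2}$ for $\rho\ge1$.

First consider $B=U(\tau)f(H)(P-Q)$ with $\tau\ge0$. Let $\rho=\max(1,\vartheta\tau/4)$.
Write $\psi=\sum_{j\in\Z}\psi_j$, where $\psi_0$ is the part with $|A|\le\rho$ and
$\psi_{\pm j}$, $j\ge1$, is the part with $2^{j-1}\rho<\pm A\le2^j\rho$. Decompose $\phi$ in the
same way. Then
\[
\|\psi_j\|_2+\|\phi_{-j}\|_2\les
\begin{cases}(2^{j}\rho)^{1/2},&j\ge0,\\ (2^{|j|}\rho)^{-2},&j<0.\end{cases}
\]
For the pairs with $j<0$ and $k\ge j-1$ we use only $\|B\|\les1$. Their total contribution to
$\sum|\la B\psi_j,\phi_k\ra|$ is at most a constant times
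\[
\sum_{j<0}(2^{|j|}\rho)^{-2}(2^{|j|}\rho)^{1/2}\les\rho^{-3/2}.
\]
The pairs with $k>0$ and $j\le k+1$ are treated in the same way. Every remaining pair
satisfies $k\le0\le j$, or $k\le j-2$ with $j,k$ of the same sign. For these,
\eqref{eq:prop} gains a factor $(2^{\max(|j|,|k|)}\rho)^{-n}$. Hence
$|(B\psi,\psi')|\les\la\tau\ra^{-3/2}$.

Now write $T(\tau)=\one_{\tau>0}U(\tau)f(H)+f_\tau(H)$. Up to a sign, $f_\tau(E)$ is the
integral of $\hat f(\tau-\sigma)e^{-i\sigma E}$ over a half-line on which
$|\tau-\sigma|=|\tau|+|\sigma|$. Integration by parts gives
$|\partial_E^kf_\tau|\les\la\tau\ra^{-2}\la E\ra^{-1-k}$ for every $k$. By the
Helffer--Sj\"ostrand formula and \eqref{eq:Q}, the operator $\la\tau\ra^2f_\tau(H)(P-Q)$ and its
iterated commutators with $A$ are bounded uniformly in $\tau$. The preceding argument applies
to this operator with $\rho=1$ and with \eqref{eq:offdiag} in place of \eqref{eq:prop}.
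\qed

\section{The Incoming Case}\label{sec:in}

In this section we split channel data into outgoing functions and initial values of
approximate solutions. The concentration of a function about some point is measured by
\[
[\psi]=\inf_{x_0\in X}\|\la x-x_0\ra^2\psi\|_2 .
\]

\begin{theorem}\label{thm:in}
Fix $f\in C_c^\infty(\R)$ and finitely many channels with $\lambda_\alpha\notin\supp f$.
There is a $\fG$-invariant family $\cV\subset C^1([0,\infty);H^2(X))$ with the following
properties. Here $F=(i\partial_s-H)v$, and the constants are uniform in $v,v'\in\cV$.
\begin{enumerate}
\item[(i)] $[v(0)]+\|F(s)\|_2\les1$, and
\[
\sup_{x_0}\|\la x-x_0\ra^{-2}v(s)\|_2+\|\la x\ra^{-2}F(s)\|_2+\|F(s)\|_+\les\la s\ra^{-\frac32}.
\]
\item[(ii)] For $t\ge0$,
$\displaystyle\int_0^t\big|\big(F(s),v'(t-s)\big)\big|\,ds\les\la t\ra^{-\frac32}$.
\item[(iii)] For each of the given channels and each $\psi\in L^1\cap L^2$,
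\[
f(H)\Pi_\alpha\psi=\sum_nc_nf(H)\psi_n,\qquad\sum_n|c_n|\les\|\psi\|_1,
\]
where each $\psi_n$ either equals $v(0)$ for some $v\in\cV$ or satisfies
$[\psi_n]+\|\psi_n\|_+\le1$.
\end{enumerate}
\end{theorem}

Enlarge the set of channels so that it is $\fG$-invariant. While a channel is fixed we write
$h$, $\lambda$, $\Pi$ for $h_a$, $\lambda_\alpha$, $\Pi_\alpha$.

\subsection{Distorted Plane Waves}

Let $\cS$ be the Fr\'echet space of all $\varphi\in\cK_a$ such that
$\la z\ra^kA_z^j\varphi\in H^2$ for every $j$ and $k$. The iterated commutators of $h$ with $A_z$
are linear combinations of $\Delta_z$ and the potential of $h$. For $\zeta$ outside the spectrum of
$h|_{\cK_a}$, the resolvent maps polynomially weighted $L^2$ spaces to the corresponding
weighted $H^2$ spaces. Hence $(h-\zeta)^{-1}$ acts continuously on $\cS$. So do $\Pi$ and the
reduced resolvent $(h-\lambda)^{-1}(1-\Pi)$, being contour integrals of the resolvent.
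Since $\cS$ is dense in $\cK_a$ and $\Pi$ has finite rank, $\Ran\Pi\subset\cS$.

Let $\sum_jW_j(y,z)$ be the Taylor series of $I_a$ in $z$. The term $W_j$ is a homogeneous
polynomial of degree $j$ in $z$, it is homogeneous of degree $-1-j$ in $y$, and multiplication by
it preserves $\cS$. The leading term is the scalar $W_0=\kappa/|y|$, with $\kappa\in\R$.
For $\varphi$ in a bounded subset of $\cS$,
\begin{equation}\label{eq:multipole}
\Big\|\la z\ra^k\Big(I_a-\sum_{j<n}W_j\Big)\varphi\Big\|_{L^2_z}\les|y|^{-n-1},\qquad|y|\ge1 .
\end{equation}
For $|z|\le c|y|$ this is Taylor's theorem. For $|z|\ge c|y|$ it follows from the decay of
$\varphi$ and Hardy's inequality. Indeed each $x_i-x_j$ occurring in $I_a$ is a nonzero multiple of
$y$ plus a linear function of $z$ which is either zero or onto $\R^3$. For the same reason
$\|\la z\ra^kI_a\varphi\|_{L^2_z}\les|y|^{-1}$ when $|y|\le1$.

On the set $\Omega=\{(y,\eta):y\ne0,\ \eta\ne0,\ \hat y\ne\hat\eta\}$ define the usual Coulomb phase
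\[
\Theta(y,\eta)=\frac\kappa{2|\eta|}\log\big(|y|-y\cdot\hat\eta\big),
\qquad\text{so that}\quad2\eta\cdot\nabla_y\Theta+W_0=0 .
\]

\begin{lemma}\label{lem:WKB}
Let $\varphi\in\Ran\Pi$. There are smooth functions $b_1,b_2,b_3:\Omega\to\cS$, with $b_j$
homogeneous of degree $-j$ in $y$ and $b_1=\Pi b_1$, such that $b=\varphi+b_1+b_2+b_3$ satisfies
\[
(H-|\eta|^2-\lambda)\big(e^{iy\cdot\eta+i\Theta}b\big)=e^{iy\cdot\eta+i\Theta}\tilde b,
\qquad\big\|\la z\ra^kA^j\partial_\eta^l\tilde b\big\|_{L^2_z}\les|y|^{-4}.
\]
The bound holds for all $j,k,l$, uniformly for $|y|\ge1$, $\hat y\cdot\hat\eta\le\frac34$ and
$\eta$ in a compact subset of $\R^3\setminus\{0\}$.
\end{lemma}
\begin{proof}
Conjugation by $e^{iy\cdot\eta+i\Theta}$ turns $H-|\eta|^2-\lambda$ into
\[
(h-\lambda)-2i\eta\cdot\nabla_y+\mathcal L+W_2+\tilde W,
\]
where $\mathcal L=-(\nabla_y+i\nabla_y\Theta)^2+W_1$ lowers the degree of homogeneity in $y$ by two
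and $\tilde W=I_a-W_0-W_1-W_2$. When this operator is applied to $b$, the terms of degrees $0$ and
$-1$ vanish because $\varphi,b_1\in\Ran\Pi$. Those of degrees $-2$ and $-3$ vanish if
\begin{align*}
2i\eta\cdot\nabla_yb_1&=\Pi\mathcal L\varphi,&
(h-\lambda)b_2&=-(1-\Pi)\mathcal L\varphi,\\
2i\eta\cdot\nabla_y\Pi b_2&=\Pi(\mathcal Lb_1+W_2\varphi),&
(h-\lambda)b_3&=(1-\Pi)(2i\eta\cdot\nabla_yb_2-\mathcal Lb_1-W_2\varphi).
\end{align*}
We solve these in the order written. The equations on the right determine $(1-\Pi)b_2$ and
$(1-\Pi)b_3$ through the reduced resolvent, and we set $\Pi b_3=0$. The equations on the left have
the form $\eta\cdot\nabla_yu=w$ with $w$ homogeneous of degree $-2$ or $-3$. They are solved by
$u=\int_0^\infty w(y-s\eta,\eta)\,ds$, which converges because the backward ray stays in $\Omega$.

What is left is $\tilde b$. It consists of smooth $\cS$-valued terms of degree at most $-4$,
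together with $\tilde Wb$. As a function of $x=(y,z)$, $\tilde W$ is homogeneous of degree $-1$.
Thus $[A,\tilde W]=i\tilde W$, and \eqref{eq:multipole} gives the required bounds for $\tilde Wb$.
\end{proof}

\subsection{Approximate Solutions}

Choose $g\in C_c^\infty(\R)$ equal to one on $\supp f$ and vanishing near the given thresholds.
Choose $c_0>0$ so that $c_0\le|\eta|\le c_0^{-1}$ whenever $|\eta|^2+\lambda\in\supp g$. Let
$\chi(y,\eta)=\chi_0(|y|)\chi_1(\hat y\cdot\hat\eta)$, where $\chi_0$ rises smoothly from $0$ to $1$ on
$[1,2]$ and $\chi_1$ falls smoothly from $1$ to $0$ on $[\frac12,\frac34]$.

An element of $\cV$ is specified by a channel, a unit vector $\varphi\in\Ran\Pi$, a point $y_0$ with
$R=|y_0|\ge R_0$, and a function $\gamma$ in a fixed bounded subset of $C_c^\infty(\R^3)$ with
\[
\supp\gamma\subset\big\{c_0\le|\eta|\le c_0^{-1},\ \hat y_0\cdot\hat\eta\le\tfrac14\big\}.
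\]
The large constant $R_0$ and the bounded set are determined in Section~\ref{sec:decomp}. We put
\begin{equation}\label{eq:v}
v=e^{-is\lambda}I[\chi b],\qquad
I[q](s,y)=\int e^{i(y-y_0)\cdot\eta-is|\eta|^2}\,
e^{i\Theta(y,\eta)-i\Theta(y_0,\eta)}q(y,\eta)\gamma(\eta)\,d\eta .
\end{equation}
The construction commutes with $\fG$, so $\cV$ is $\fG$-invariant once the bounded set is taken
to be invariant under orthogonal transformations.

Call $q$ an \emph{amplitude of order $-n$} if it is supported in $\supp\chi$ and
$\partial_y^k\partial_\eta^lq=O(|y|^{-n-|k|})$ in $\cS$ for $\eta\in\supp\gamma$.

\begin{lemma}\label{lem:phase}
Let $q$ be an amplitude of order $-n$. The following bounds hold in $\cS$, uniformly in $y_0$.
\begin{enumerate}
\item[(a)] Suppose $|y-y_0-2s\eta|\gtrsim s+|y-y_0|$ for all $\eta$ in the support of the integrand.
Then $I[q]$ and its $y$-derivatives are $O(|y|^{-n}\la s+|y-y_0|\ra^{-\infty})$. This is the case
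unless $c_0s\le|y-y_0|\le4s/c_0$ and $|y|\le CR$.
\item[(b)] For $s\ge1$ we have $I[q]=s^{-3/2}e^{i|y-y_0|^2/4s}\,G(s,y)$, where
\[
\partial_y^kG=O\Big(|y|^{-n}\min(|y|,s)^{-|k|}\Big\la\frac{y-y_0}s\Big\ra^{-\infty}\Big).
\]
\end{enumerate}
In particular $I[q]=O(\la s\ra^{-3/2}|y|^{-n})$. This last bound holds in any norm in $z$ in which the
$\eta$-derivatives of $q$ are $O(|y|^{-n})$, with no smoothness in $y$.
\end{lemma}
\begin{proof}
Let $\tilde q=e^{i\Theta(y,\eta)-i\Theta(y_0,\eta)}q\gamma$. A $y$-derivative of $\tilde q$ gains $|y|^{-1}$.
An $\eta$-derivative costs
\[
\ell=1+\big|\log(|y|/R)\big|\le1+\log(1+|y-y_0|),
\]
where we used $|y|,R\ge1$. Integration by parts in $\eta$ proves the first assertion of (a). For the
second, recall that $c_0\le|\eta|\le c_0^{-1}$, and note that $\hat y\cdot\hat\eta\le\frac34$ implies
$|y-2s\eta|\gtrsim|y|+s$.

By (a), it suffices to prove (b) where $|y-y_0|\sim s$ and $|y|\le CR$. Completing the square gives
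\[
G(s,y)=\int e^{-i|\xi|^2}\,\tilde q\Big(y,\frac{y-y_0}{2s}+\frac\xi{\sqrt s}\Big)\,d\xi .
\]
Four integrations by parts with $(1+2i\xi\cdot\nabla_\xi)/(1+4|\xi|^2)$ bound such an integral by the
$C^4$ norm of the amplitude in $\xi$. A $\xi$-derivative costs $\ell/\sqrt s\les1$. A $y$-derivative of
$G$ brings a factor $|y|^{-1}+\ell/s$. If $|y|\ge R/2$, then $\ell\les1$. If $|y|\le R/2$, then $s\sim R$
and $\ell/s\les|y|^{-1}$. This proves (b). The last assertion follows from the same argument for
$s\ge1$, and is trivial for $s\le1$.
\end{proof}

The error $F=(i\partial_s-H)v$ has a main part, which comes from the angular cutoff, and a
localized part.

\begin{lemma}\label{lem:F}
We have $F=F_1+F_2$, where
\begin{equation}\label{eq:F2}
\|\la x\ra^2F_2(s)\|_2+\|A^2F_2(s)\|_2\les\la s\ra^{-\frac32}
\end{equation}
and $F_1=s^{-3/2}e^{i|y-y_0|^2/4s}G_1(s,y)$ with $\partial_y^kG_1=O(|y|^{-1-|k|})$ in $\cS$. On the
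support of $G_1$, the velocity $w=(y-y_0)/s$ satisfies
\begin{equation}\label{eq:supp}
|w|\sim1,\qquad0.4\le\hat y\cdot\hat w\le0.85,\qquad\text{and}\qquad
|y|\ge1,\quad s\ge1,\quad s\gtrsim|y|+R .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:WKB}, $F=e^{-is\lambda}I[q_1+q_2]$. Here $q_1$ collects the terms in which $\chi_1$ is
differentiated. It is an amplitude of order $-1$ supported in
$\frac12\le\hat y\cdot\hat\eta\le\frac34$. The remainder $q_2$ obeys the same bounds as $\tilde b$. We have
\[
AI[q]=I\big[(A+y\cdot\eta+\tfrac{\kappa}{2|\eta|})q\big].
\]
Since $|y|^{-2}$ is square integrable on $|y|\ge1$, the last assertion of Lemma~\ref{lem:phase} shows
that $I[q_2]$ satisfies \eqref{eq:F2}.

On the support of $q_1\gamma$ we have $\hat y\cdot\hat\eta\ge\frac12$ and $\hat y_0\cdot\hat\eta\le\frac14$.
The angle between $y$ and $y_0$ is therefore bounded below, and $|y-y_0|\gtrsim|y|+R$. Let $\omega$ be a
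smooth function of $|w|$ and $\hat y\cdot\hat w$ which equals one when $c_0\le|w|\le4/c_0$ and
$0.45\le\hat y\cdot\hat w\le0.8$, and is supported where the first two conditions in \eqref{eq:supp} hold.
On the support of $I[q_1]$ it satisfies $\partial_y^k\omega=O(|y|^{-|k|})$. Where $\omega\ne1$,
Lemma~\ref{lem:phase}(a) applies, so $(1-\omega)I[q_1]$ and its derivatives are
$O((s+|y|)^{-\infty})$. We include this term in $F_2$ and set $F_1=e^{-is\lambda}\omega I[q_1]$. Its
properties follow from Lemma~\ref{lem:phase}(b), provided $R_0$ is large enough to force $s\ge1$.
\end{proof}

\begin{lemma}\label{lem:Fout}
$\|F_1(s)\|_+\les s^{-3/2}$. Moreover, suppose $\gamma_+$ satisfies the conditions imposed on $\gamma$,
except that $\hat y_0\cdot\hat\eta\ge\frac18$ on its support. Then
$\psi_+=\varphi(z)\int e^{i(y-y_0)\cdot\eta}\gamma_+(\eta)\,d\eta$ satisfies $[\psi_+]+\|\psi_+\|_+\les1$.
\end{lemma}
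\begin{proof}
Let $\Phi=|y-y_0|^2/4s$, and let $G$ be a smooth dyadic piece of $G_1$ on which $|y|\sim r$. Then
$\|A^jG\|_2\les r^{1/2}$ for every $j$. Also $e^{-i\Phi}Ae^{i\Phi}=A+p$ with $p=y\cdot w/2$. By
\eqref{eq:supp}, $p\ge2cr$ and $(y\cdot\nabla)^jp=O(r)$ on $\supp G$. For $\nu\le cr$ put
$G'=G/(p-\nu)$. Then
\[
e^{i\Phi}G=(A-\nu)e^{i\Phi}G'-e^{i\Phi}AG' .
\]
With $E_\nu=\one_{\nu-1\le A\le\nu}$, it follows that
\[
\|E_\nu e^{i\Phi}G\|_2\le\|E_\nu e^{i\Phi}G'\|_2+\|E_\nu e^{i\Phi}AG'\|_2 .
\]
Both $G'$ and $AG'$ obey the bounds for $G$ with an extra factor $(r+|\nu|)^{-1}$. Iterating, and then
summing over unit intervals, we obtain
\[
\|\one_{A\le\nu}e^{i\Phi}G\|_2\les(r+|\nu|)^{-n}\qquad\text{for }\nu\le cr\text{ and all }n.
\]
Sum this over dyadic $r\ge1$ with $\nu=-\rho$ to get $\|\one_{A\le-\rho}e^{i\Phi}G_1\|_2\les\rho^{-2}$.
With $\nu=\rho$, use it for $r\ge\rho/c$ and use $\|G\|_2\les r^{1/2}$ for smaller $r$. This gives
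$\|\one_{A\le\rho}e^{i\Phi}G_1\|_2\les\rho^{1/2}$ and proves the first claim.

Clearly $[\psi_+]\les1$. The Fourier transform in $y$ takes $A$ to $A_z-A_\eta$ and takes $\psi_+$ to a
multiple of $e^{-iy_0\cdot\eta}\gamma_+\varphi$. The argument above applies with $r=R$ and
$p=y_0\cdot\eta\gtrsim R$, and gives $\|\one_{A\le-\rho}\psi_+\|_2\les\rho^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:in}(i)]
Set $\|u\|_a=\sup_y\|\la z\ra^4u(y,\cdot)\|_{L^2_z}$. Lemmas~\ref{lem:phase} and \ref{lem:F} give
\begin{equation}\label{eq:supy}
\|v(s)\|_a+\|F_1(s)\|_a\les\la s\ra^{-\frac32}.
\end{equation}
Since $\la y\ra^{-2}\in L^2(\R^3)$, we have $\|\la x-x_0\ra^{-2}u\|_2\les\|u\|_a$ for every $x_0$. The bound on
$\|F(s)\|_+$ follows from Lemma~\ref{lem:Fout}, \eqref{eq:F2} and \eqref{eq:locout}. Lemma~\ref{lem:phase}(a)
with $s=0$ gives $[v(0)]\les1$. Finally $\|F_1(s)\|_2\les s^{-1}$, because $|y|\les s$ on its support.
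\end{proof}

\subsection{The Overlap of Two Waves}

\begin{proof}[Proof of Theorem~\ref{thm:in}(ii)]
Write $\sigma=t-s$. Any contribution to the integrand of size $\la s\ra^{-3/2}\la\sigma\ra^{-3/2}$ is acceptable.
This disposes of $F_2$, by \eqref{eq:F2} and part (i). It also disposes of $F_1$ when $v$ and $v'$ belong to
different partitions $a\ne a'$. In that case $z_a=z_{a'}=0$ only at $x=0$, so
$\la x\ra\les\la z_a\ra\la z_{a'}\ra$. Hence $|(F_1,v')|\les\|F_1\|_a\|v'\|_{a'}$, and \eqref{eq:supy} applies.

Suppose then that $a=a'$, and let $y_1$ be the starting point of $v'$. For $\sigma\le1$, Lemma~\ref{lem:phase}
shows that $v'(\sigma)$ is bounded in $L^1_yL^2_z$, so these times contribute $O(\la t\ra^{-3/2})$. It remains to
consider $1\le s\le t-1$. Put
\[
\tau=\frac{s\sigma}t,\qquad w_*=\frac{y_1-y_0}t,\qquad y_*=y_*(s)=y_0+sw_* .
\]
Then $\tau\sim\min(s,\sigma)$, $\ \tau\ge\frac12$, $\ |d\tau/ds|\le1$, and
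\[
\frac{|y-y_0|^2}{4s}+\frac{|y-y_1|^2}{4\sigma}=\frac{|y-y_*|^2}{4\tau}+\frac{|y_1-y_0|^2}{4t}.
\]
Let $G'$ be the function given by Lemma~\ref{lem:phase}(b) for $v'$. Split $\int G_1\cdot G'\,dz$ into smooth
dyadic pieces $G_r(y)$ supported in $r/2\le|y|\le2r$. By \eqref{eq:supp} only $1\le r\les s$ occur, and
\[
\big|(F_1(s),v'(\sigma))\big|\le t^{-\frac32}\sum_rJ_r(s),\qquad
J_r=\tau^{-\frac32}\Big|\int e^{i|y-y_*|^2/4\tau}G_r(y)\,dy\Big| .
\]
We must show that $\sum_r\int J_r\,ds\les1$. By Parseval's identity,
\begin{equation}\label{eq:Wiener}
J_r\les\|\widehat{G_r}\|_1\les\|G_r\|_2^{1/4}\|\nabla^2G_r\|_2^{3/4}.
\end{equation}
Let $\eps>0$ be a small constant.

\smallskip\noindent
\emph{The range $\sigma\le\eps r$.}
Here $|\partial^kG_r|\les r^{-1}\sigma^{-|k|}\la(y-y_1)/\sigma\ra^{-2}$, so \eqref{eq:Wiener} gives $J_r\les r^{-1}$.
Each of the boundedly many $r$ with $\frac18\le r/|y_1|\le8$ therefore contributes $O(1)$. For the other $r$ we have
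$|y-y_1|\ge r/4>4\sigma/c_0$ on $\supp G_r$. Lemma~\ref{lem:phase}(a) then gives $J_r=O(r^{-\infty})$, which can be
integrated over $\sigma\le\eps r$ and summed.

\smallskip\noindent
\emph{The range $\sigma>\eps r$.}
Now $|\partial^kG_r|\les r^{-1-|k|}$, and again $J_r\les r^{-1}$. Let $\delta$ be the distance from $y_*$ to
$\supp G_r$. Three integrations by parts show that
\begin{equation}\label{eq:nonstat}
J_r\les\tau^{-\frac32}r^2\Big(\frac\tau{r\delta}\Big)^3\qquad\text{if }\delta\gtrsim r .
\end{equation}
On $\supp G_r$ we have $y-y_*=s(w-w_*)$ and $|w|\ge c$. If $|w_*|\le c/2$, then
$\delta\gtrsim s\gtrsim\max(r,\tau)$. In that case \eqref{eq:nonstat} gives $\sum_rJ_r\les\tau^{-3/2}$, whose integral
over $[1,t-1]$ is bounded.

We may therefore assume $|w_*|\ge c/2$. Then $|y_*(s)|\gtrsim|s-s_0|$, where $s_0$ is the point of $[1,t-1]$ at
which $|y_*|$ is least. There are three kinds of terms.

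\emph{Small scales: $r\le\sqrt\tau$.} The factor $e^{i|y|^2/4\tau}$ can be absorbed into $G_r$, and what remains is
a Fourier transform evaluated at $y_*/2\tau$. Hence $J_r\les\tau^{-3/2}r^2\la r|y_*|/\tau\ra^{-3}$, and the sum of
these terms is at most a constant times
\begin{equation}\label{eq:Fresnel}
\frac{\sqrt\tau}{\tau+|y_*|^2}.
\end{equation}
Let $\tau_0=\tau(s_0)$ and $u=|s-s_0|$. Since $|\tau-\tau_0|\le u$ and $\tau,\tau_0\ge\frac12$, the integral of
\eqref{eq:Fresnel} is bounded by a multiple of
\[
\int_0^\infty\frac{\sqrt{\tau_0}+\sqrt u}{\tau_0+u^2}\,du\les1 .
\]

\emph{Large scales with no stationary point: $r>\sqrt\tau$ and $\delta\ge\eps r$.} Then $\delta\gtrsim r+|y_*|$, and
\eqref{eq:nonstat} bounds $J_r$ by $\sqrt\tau/r$ times \eqref{eq:Fresnel}. The sum over $r$ is again controlled by
\eqref{eq:Fresnel}.

\emph{Large scales with a stationary point: $r>\sqrt\tau$ and $\delta<\eps r$.} There is a point $y\in\supp G_r$ with
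$|y-y_*|<\eps r$, and hence with $|w-w_*|\les\eps$. By \eqref{eq:supp}, $|y_*|\sim r$ and
$0.3\le\hat y_*\cdot\hat w_*\le0.9$. It follows that $r$ is comparable to the distance from the origin to the line
through $y_0$ and $y_1$. This distance does not depend on $s$, so only boundedly many $r$ occur. For each of them,
the set of $s$ with $|y_*(s)|\les r$ has measure $O(r)$, and $J_r\les r^{-1}$. These terms also contribute $O(1)$.
\end{proof}

\subsection{Decomposition of the Data}\label{sec:decomp}

\begin{proof}[Proof of Theorem~\ref{thm:in}(iii)]
Call a function of either of the two types in (iii) \emph{elementary}. By \eqref{eq:local} and \eqref{eq:locout},
\begin{equation}\label{eq:elem}
f(H)\phi=f(H)g(H)\phi,\qquad[g(H)\phi]+\|g(H)\phi\|_+\les\|\la x\ra^2\phi\|_2 .
\end{equation}
Thus any $\phi$ with $\|\la x\ra^2\phi\|_2\les1$ may be replaced by a bounded multiple of an elementary function.

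Expand $\Pi\psi$ in a fixed orthonormal basis of $\Ran\Pi$, and split the coefficients, which lie in $L^1(\R^3)$, over unit
cubes. It is then enough to consider $\psi=u(y)\varphi(z)$, where $\|u\|_1=1$ and $u$ is supported in a unit cube centered at
$y_0$. We will show that $f(H)\psi=f(H)(\psi^\sharp+\psi^\flat)$, where $\psi^\sharp$ is a bounded combination of at most three
elementary functions and $\psi^\flat=\Pi\psi^\flat$ has coefficients of total $L^1$ norm at most $\frac12$. Iteration then
proves (iii), because $f(H)$ maps $L^1$ to $L^2$.

If $R=|y_0|\le R_0$, the Gaussian bound for $e^{-H}$ and \eqref{eq:local} give $\|\la x\ra^2g(H)\psi\|_2\les1$, so
\eqref{eq:elem} suffices. Suppose $R>R_0$, and put $H'=H_a+\kappa\la y\ra^{-1}$. Then
$(H'-\zeta)^{-1}\psi=u_\zeta(y)\varphi(z)$. Because $L^1(\R^3)\subset H^{-2}(\R^3)$, the dual of \eqref{eq:local} bounds
$\|\la y-y_0\ra^ku_\zeta\|_2$ by a power of $|\Im\zeta|^{-1}$. Since $u$ vanishes near the origin, interior regularity gives the
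same bound for $\sup_{|y|\le1}|u_\zeta|$. Now use \eqref{eq:HS}, \eqref{eq:local}, and \eqref{eq:multipole} with $n=1$,
together with the bound stated there for $|y|\le1$. The result is
\begin{equation}\label{eq:e1}
\big\|\la x\ra^2\big(g(H)-g(H')\big)\psi\big\|_2\les1 .
\end{equation}
Next, $(g(H')-g(H_a))\psi=u_1(y)\varphi(z)$. Since $\la y\ra^{-1}\les R^{-1}\la y-y_0\ra$, formula \eqref{eq:HS} gives
\begin{equation}\label{eq:e2}
\|u_1\|_1\les\|\la y-y_0\ra^2u_1\|_2\les R^{-1}.
\end{equation}
Finally,
\[
g(H_a)\psi=\varphi(z)\int e^{i(y-y_0)\cdot\eta}\gamma_0(\eta)\,d\eta,\qquad
\gamma_0=(2\pi)^{-3}g(|\eta|^2+\lambda)\,e^{iy_0\cdot\eta}\hat u(\eta),
\]
and $\gamma_0$ lies in a bounded subset of $C_c^\infty$ independent of $u$ and $y_0$. Split $\gamma_0=\gamma+\gamma_+$ by a smooth
cutoff in $\hat y_0\cdot\hat\eta$, so that this quantity is at most $\frac14$ on $\supp\gamma$ and at least $\frac18$ on
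$\supp\gamma_+$. This fixes the bounded set in the definition of $\cV$. Write $g(H_a)\psi=\psi_-+\psi_+$ accordingly. By
Lemma~\ref{lem:Fout}, $\psi_+$ is a bounded multiple of an elementary function.

Let $v\in\cV$ be the wave \eqref{eq:v} with the data $\varphi$, $y_0$, $\gamma$. Since $(1-\Pi)\chi b$ has order $-2$,
Lemma~\ref{lem:phase}(a) gives
\begin{equation}\label{eq:e3}
\|\la x\ra^2(1-\Pi)v(0)\|_2\les1 .
\end{equation}
If $|y-y_0|\le R/10$, then $\chi=1$ on $\supp\gamma$. There the difference
$e^{i\Theta(y,\eta)-i\Theta(y_0,\eta)}\Pi b-\varphi$ and its $\eta$-derivatives are $O(\la y-y_0\ra/R)$. If $|y-y_0|\ge R/10$, then
$v(0)$ and $\psi_-$ are both $O(\la y-y_0\ra^{-\infty})$. Integrating by parts in $\eta$, we conclude that
\begin{equation}\label{eq:e4}
\psi_--\Pi v(0)=O\big(R^{-1}\la y-y_0\ra^{-4}\big).
\end{equation}
Thus $g(H)\psi$ is the sum of $v(0)$, $\psi_+$, and four errors. The errors \eqref{eq:e1} and \eqref{eq:e3} are handled by
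\eqref{eq:elem}. The errors \eqref{eq:e2} and \eqref{eq:e4} make up $\psi^\flat$. Their constants do not depend on $R_0$, so
$\psi^\flat$ is as small as required once $R_0$ is large.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:channel}}\label{sec:proof}

Let $f$ be supported in the set of regular energies, and consider the symmetric bilinear form
\[
K_t(\psi,\psi')=\big(U(t)f(H)P_c\psi,\psi'\big).
\]
It depends on each argument only through its image under $Pf(H)$. By complex conjugation we may assume $t\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:channel}]
By Theorem~\ref{thm:in}(iii) and \eqref{eq:elem}, it is enough to show that $|K_t(\psi,\psi')|\les\la t\ra^{-3/2}$ when $\psi$ and
$\psi'$ are elementary. If $\psi=v(0)$ with $v\in\cV$, let $\mu(ds)=iF(s)\,ds$. If $\psi$ is of the second type, let $v=0$ and
$\mu=\psi\,\delta_0$. In both cases Duhamel's formula reads
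\[
U(t)\psi=v(t)+\int_{[0,t]}U(t-s)\,\mu(ds).
\]
Define $v'$ and $\mu'$ from $\psi'$ in the same way. Put $\tilde P=P-Q$ and $k(t)=(\tilde PU(t)\psi,\psi')$. Apply Duhamel's formula
to $\psi$, move the propagator across the pairing, and apply the formula to $\psi'$. For $t\ge0$ this gives $k=k_1+k_2$, where
\begin{align*}
k_1(t)&=\big(\tilde Pv(t),\psi'\big)+\int_{[0,t]}\big(\mu(ds),\tilde Pv'(t-s)\big),\\
k_2(t)&=\iint_{s,s'\ge0,\ s+s'\le t}\big(\tilde PU(t-s-s')\mu(ds),\mu'(ds')\big).
\end{align*}

We claim that $|k_1(t)|\les\la t\ra^{-3/2}$. The terms containing $Q$ are bounded by \eqref{eq:Q} and Theorem~\ref{thm:in}(i).
In the other terms, $Pv$ and $Pv'$ are zero or averages of elements of $\cV$. Their pairings with $\psi'$ or $\psi$ are bounded by
part (i), since $[\psi]+[\psi']\les1$. The pairing with $F$ is bounded by part (ii). This proves the claim.

Now $K_t(\psi,\psi')=\int\hat f(t-t')k(t')\,dt'$. Since $k$ is bounded and $\hat f$ is a Schwartz function, the range $t'<0$
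contributes $O(\la t\ra^{-\infty})$, and $k_1$ contributes $O(\la t\ra^{-3/2})$. By Fubini's theorem, which applies because
$\|F(s)\|_2\les1$, the contribution of $k_2$ is
\[
\iint_{s,s'\ge0}\big(\tilde PT(t-s-s')\mu(ds),\mu'(ds')\big).
\]
Let $m(ds)=\delta_0+\la s\ra^{-3/2}ds$. By Theorem~\ref{thm:out} and Theorem~\ref{thm:in}(i), the last expression is bounded by a
multiple of
\[
\iint_{s,s'\ge0}\la t-s-s'\ra^{-\frac32}\,m(ds)\,m(ds')\les\la t\ra^{-\frac32}.\qedhere
\]
\end{proof}

To pass to Theorem~\ref{thm:main} we show that, below $\Sigma$, arbitrary integrable data are equivalent to channel data plus
localized data.

\begin{lemma}\label{lem:reduce}
Let $f\in C_c^\infty((-\infty,\Sigma))$. There is a finite set of channels such that for every $\psi\in L^1\cap L^2$,
\[
Pf(H)\psi=Pf(H)\Big(\psi_0+\sum_\alpha\Pi_\alpha\psi_\alpha\Big),\qquad
\|\la x\ra^2\psi_0\|_2+\sum_\alpha\|\psi_\alpha\|_{L^1\cap L^2}\les\|\psi\|_1 .
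\]
\end{lemma}
\begin{proof}
Tile $X$ by unit cubes, and let $\|\phi\|_*$ be the sum of the $L^2$ norms of $\phi$ over these cubes. This norm dominates the $L^1$
and $L^2$ norms. For large $k$ it is dominated by $\|\la x-x_0\ra^k\phi\|_2$, uniformly in $x_0$. Take
$g\in C_c^\infty((-\infty,\Sigma))$ equal to one on $\supp f$. The Gaussian bound and \eqref{eq:local} give
$\|g(H)\psi\|_*\les\|\psi\|_1$. It is therefore enough to prove the lemma with $\|\psi\|_*$ in place of $\|\psi\|_1$.

Let $\psi$ be supported in a single cube, with center $x_0$, and let $\|\psi\|_2=1$. If $R=|x_0|$ is less than a large constant,
put $\psi$ into $\psi_0$. Otherwise choose $a$ so that \eqref{eq:sep} holds at $x_0$. Then $|I_a|\les R^{-1}$ for $|x-x_0|\le c'R$.
Using Hardy's inequality outside this ball, we get
\[
\|\la x-x_0\ra^kI_a\phi\|_2\les R^{-1}\|\la x-x_0\ra^{k+1}\phi\|_{H^1}.
\]
By \eqref{eq:HS} and \eqref{eq:local}, the function $\psi^\flat=(g(H)-g(H_a))\psi$ satisfies $\|\psi^\flat\|_*\le C/R\le\frac12$.
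Since $Pf(H)=Pf(H)P_a$, formula \eqref{eq:finite} gives
\[
Pf(H)\psi=Pf(H)\Big(\sum_\alpha\Pi_\alpha g(H_a)\psi+\psi^\flat\Big),\qquad\|g(H_a)\psi\|_*\les1 .
\]
Repeat the argument on the cubes of $\psi^\flat$ and sum the resulting geometric series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:Mourre}, $f$ is supported in the set of regular energies. Apply Lemma~\ref{lem:reduce} to both arguments
of $K_t$ and then use Theorem~\ref{thm:channel}. This gives $|K_t(\psi,\psi')|\les\la t\ra^{-3/2}\|\psi\|_1\|\psi'\|_1$, which is
\eqref{eq:main}.

For the lower bound, choose $\psi\in C_c^\infty$ such that $u(t)=U(t)f(H)P_c\psi$ has $L^2$ norm one. By \eqref{eq:local} and
\eqref{eq:Q} we have $|x|u(0)\in L^2$. Since $\nabla u(t)$ is bounded in $L^2$, it follows that $\||x|u(t)\|_2\les\la t\ra$.
As in the proof of Proposition~\ref{prop:Mourre},
\[
f(H)P=\sum_aj_a\sum_\alpha\Pi_\alpha f(H_a)j_aP+K
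\]
with $K$ compact, the inner sum being over finitely many channels belonging to $a$. Hence
$\|\one_{\{\min_a|z_a|\ge\rho\}}f(H)P\|\to0$ as $\rho\to\infty$. For a sufficiently large $\rho$ independent of $t$, at least half of
the mass of $u(t)$ therefore lies in
\[
\big\{|x|\le\rho\la t\ra,\ \min_a|z_a|\le\rho\big\}.
\]
This set has volume $O(\la t\ra^3)$, so $\|u(t)\|_\infty\gtrsim\la t\ra^{-3/2}$.
\end{proof}

{\bf Remark.}
For regular energies, the hypothesis $\supp f\subset(-\infty,\Sigma)$ enters the upper bound only through Lemma~\ref{lem:reduce}.
Above $\Sigma$ a cluster may itself break up, and its fragments may collide with the other cluster far from the origin. An extension
of \eqref{eq:main} to those energies along the present lines would require approximate solutions that follow such collisions.

\begin{thebibliography}{99}

\bibitem{Ash} S.~Ashida, \emph{Propagation estimates for two-cluster scattering channels of $N$-body Schr\"odinger operators},
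arXiv:1808.07179.

\bibitem{BG} M.~Beceanu and M.~Goldberg, \emph{Schr\"odinger dispersive estimates for a scaling-critical class of potentials},
Comm. Math. Phys. {\bf 314} (2012).

\bibitem{BTVZ} A.~Black, E.~Toprak, B.~Vergara and J.~Zou, \emph{Pointwise decay for radial solutions of the Schr\"odinger
equation with a repulsive Coulomb potential}, preprint (2023).

\bibitem{Bom} A.~Bommier, \emph{Propri\'et\'es de la matrice de diffusion, 2-amas--$k$-amas, pour les probl\`emes \`a $N$ corps \`a
longue port\'ee}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 59} (1993).

\bibitem{Der} J.~Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems},
Ann. of Math. {\bf 138} (1993).

\bibitem{FH1} R.~Froese and I.~Herbst, \emph{A new proof of the Mourre estimate}, Duke Math. J. {\bf 49} (1982).

\bibitem{FH2} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger
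operators}, Comm. Math. Phys. {\bf 87} (1982).

\bibitem{GJZ} X.~Gao, Q.~Jia and J.~Zhang, \emph{Sharp dispersive estimates for the Schr\"odinger equation with an attractive
Coulomb potential}, arXiv:2609.13639.

\bibitem{Gol} M.~Goldberg, \emph{Dispersive bounds for the three-dimensional Schr\"odinger equation with almost critical
potentials}, Geom. Funct. Anal. {\bf 16} (2006); arXiv:math/0409327.

\bibitem{GS} M.~Goldberg and W.~Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimensions one and three},
Comm. Math. Phys. {\bf 251} (2004).

\bibitem{Hong} Y.~Hong, \emph{Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions},
Discrete Contin. Dyn. Syst. {\bf 37} (2017).

\bibitem{HT} A.~Hoshiya and K.~Taira, \emph{Dispersive estimates for Schr\"odinger operators with negative Coulomb-like potentials
in one dimension}, arXiv:2603.29731.

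\bibitem{HSS} W.~Hunziker, I.~M.~Sigal and A.~Soffer, \emph{Minimal escape velocities},
Comm. Partial Differential Equations {\bf 24} (1999); arXiv:math-ph/0002013.

\bibitem{IK} H.~Isozaki and H.~Kitada, \emph{Modified wave operators with time-independent modifiers},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 32} (1985).

\bibitem{JMP} A.~Jensen, E.~Mourre and P.~Perry, \emph{Multiple commutator estimates and resolvent smoothness in quantum scattering
theory}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 41} (1984).

\bibitem{JSS} J.-L.~Journ\'e, A.~Soffer and C.~D.~Sogge, \emph{Decay estimates for Schr\"odinger operators},
Comm. Pure Appl. Math. {\bf 44} (1991).

\bibitem{MW} J.~S.~M{\o}ller and M.~Westrich, \emph{Regularity of eigenstates in regular Mourre theory},
J. Funct. Anal. {\bf 260} (2011).

\bibitem{Mou} E.~Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators},
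Comm. Math. Phys. {\bf 78} (1981).

\bibitem{PSS} P.~Perry, I.~M.~Sigal and B.~Simon, \emph{Spectral analysis of $N$-body Schr\"odinger operators},
Ann. of Math. {\bf 114} (1981).

\bibitem{RS} I.~Rodnianski and W.~Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent
potentials}, Invent. Math. {\bf 155} (2004).

\bibitem{SS} I.~M.~Sigal and A.~Soffer, \emph{Asymptotic completeness of $N$-particle long-range scattering},
J. Amer. Math. Soc. {\bf 7} (1994).

\bibitem{Sim} B.~Simon, \emph{Schr\"odinger semigroups}, Bull. Amer. Math. Soc. {\bf 7} (1982).

\bibitem{Sk1} E.~Skibsted, \emph{Propagation estimates for $N$-body Schr\"odinger operators},
Comm. Math. Phys. {\bf 142} (1991).

\bibitem{Sk2} E.~Skibsted, \emph{Smoothness of $N$-body scattering amplitudes}, Rev. Math. Phys. {\bf 4} (1992).

\bibitem{SW} E.~Skibsted and X.~P.~Wang, \emph{Spectral analysis of $N$-body Schr\"odinger operators at two-cluster thresholds},
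arXiv:2304.11904.

\bibitem{Yaj} K.~Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators},
J. Math. Soc. Japan {\bf 47} (1995).

\end{thebibliography}

\end{document}
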